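\documentclass[11pt]{article}
\usepackage[letterpaper,hmargin=1in,vmargin=1.25in]{geometry}
\usepackage{amsfonts, amssymb, amsmath, amsthm, hyperref}

\def\R{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\Q{{\sf Q}}
\def\P{{\sf P}}
\def\I{{\sf I}}
\def\E{{\sf E}}
\def\1{{\sf 1}}
\def\B{{\cal B}}
\def\e{{\rm e}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\dft}{def}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Sharp small-set Cheeger inequalities\\ for polynomial random walks on abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Consider a random walk on a finite abelian group whose step is the value of a bounded degree polynomial map at a random point. We show that the Dirichlet eigenvalue of any set is at least the conductance of a subgroup, less $\epsilon$, where the set fills a proportion of some coset of that subgroup which depends only on $\epsilon$ and the degree. For these walks the small-set Cheeger inequality therefore holds with no square and with constant one, and cosets are extremal. A special case is the conjecture of Gowers and Janzer on non-expanding sets of tensors, which was known for matrices by the theorem of Khot, Minzer and Safra. Bounds on vertex expansion and on the smallest eigenvalue are also derived.

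\vspace{1ex}
\noindent {\bf Keywords} : Markov chain, Cheeger inequality, small-set expansion, spectral profile, Cayley graph, tensors.
\end{abstract}

\section{Introduction}

For a finite Markov kernel, the Cheeger inequality of Alon \cite{Alon}, Lawler and Sokal \cite{LS}, and Jerrum and Sinclair \cite{JS} bounds the spectral gap from below by half the square of the conductance. Montenegro \cite{Mon} used the evolving sets of Morris and Peres \cite{MP} to find sharp forms of this bound, for edge expansion, vertex expansion and the smallest eigenvalue. Goel, Montenegro and Tetali \cite{GMT} gave a version for sets of each size. In this generality the square cannot be removed, and the inequality does not say what the poorly expanding sets look like.

That last question can be hard even for one explicit walk. Take the walk on matrices over $\F_2$ which adds a random rank one matrix. Khot, Minzer and Safra \cite{KMS} proved that a set which retains the walk with constant probability must have constant density among the matrices with a few prescribed row and column combinations (see \cite{BKS} for this formulation). Their theorem completed the proof of the 2-to-2 games conjecture. Ellis, Kindler and Lifshitz \cite{EKL} later found a simpler proof through a hypercontractive inequality, and there are inequalities of this type for product spaces \cite{KLLM} and for high dimensional expanders \cite{BHKL}. Each is tailored to its own space. Gowers and Janzer \cite{GJ} conjectured an extension of the matrix theorem to tensors of any order $d$, and proved it for sets which are subspaces. To our knowledge the conjecture has remained open for every $d\geq 3$.

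We answer the question for all walks whose step is $\varphi(t)$, where $\varphi$ is a polynomial map of degree at most $d$ between finite abelian groups, $\varphi(0)=0$, and $t$ is uniform. Write $h$ for conductance and $\lambda(A)$ for the Dirichlet eigenvalue of a set $A$, so that $\lambda(A)\leq h(A)$. Theorem \ref{thm:main} says that for every nonempty $A$ and every $\epsilon\in(0,1/2]$ there is a coset $x+H$ of a subgroup with
$$
\lambda(A)\geq h(H)-\epsilon
\qquad\textrm{and}\qquad
|A\cap(x+H)|\geq \exp\left(-\epsilon^{-C_d}\right)|H|\,.
$$
The constant $C_d$ depends on the degree alone. Since $\lambda(H)=h(H)$, the first inequality is sharp up to $\epsilon$. The conjecture of Gowers and Janzer follows.

The proof uses no hypercontractivity. We find a set size at which the spectral profile is nearly flat, and compare an optimal function with its translates. A two-point inequality from \cite{Mon} then forces the ratio of the function to any translate to be nearly constant along the walk, and the polynomial structure turns this into a subgroup. Comparing an extremal object with its translates is an old idea, found in Hamidoune's work on atoms of Cayley graphs \cite{Ham} and in the Choquet--Deny theorem \cite{CD}. We also use canonical paths, as in \cite{DS}, and self-correction along cubes, in the spirit of Rubinfeld and Sudan \cite{RS}.

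Section \ref{sec:prelim} collects definitions and some facts about polynomial maps. The main theorem is proved in Section \ref{sec:main}. In Section \ref{sec:cheeger} we apply it to the spectral profile and to tensors, and Section \ref{sec:smallest} treats vertex expansion and the smallest eigenvalue. One algebraic lemma is proved in the Appendix.

%*********************** Preliminaries **************

\section{Preliminaries} \label{sec:prelim}

Throughout, $U$ and $V$ are finite abelian groups, with uniform distributions $\mu$ and $\pi$. We write $\E_t$ and $\E_x$ for uniform averages over $t\in U$ and $x\in V$, and inner products and norms of functions on $V$ are taken in $L^2(\pi)$. For a map $\varphi$ from $U$ to an abelian group let $\partial_a\varphi(t)=\varphi(t+a)-\varphi(t)$.

\begin{definition}
The map $\varphi$ is a {\em polynomial of degree at most $d$} if $\partial_{a_1}\cdots\partial_{a_{d+1}}\varphi\equiv 0$ for all $a_1,\ldots,a_{d+1}\in U$. The {\em walk generated by} $\varphi:U\to V$ is the Markov kernel on $V$ given by
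$$
\P f(x)=\E_t\, f(x+\varphi(t))\,.
$$
\end{definition}

Examples are the steps $u_1\otimes\cdots\otimes u_d$ on tensors, $u\otimes u$ on symmetric matrices, $u\wedge v$ on alternating matrices, and $(t,t^2,\ldots,t^d)$ over a finite commutative ring. The walk has stationary distribution $\pi$, and need not be reversible or irreducible. For nonempty $A\subset V$ the conductance and the Dirichlet eigenvalue are
$$
h(A)=\frac{\Q(A,A^c)}{\pi(A)}
\qquad\textrm{and}\qquad
\lambda(A)=\min\left\{\langle f,(\I-\P)f\rangle:\ \|f\|=1,\ f=0\textrm{ off }A\right\},
$$
where $\Q(A,B)=\langle \1_A,\P\1_B\rangle$ is the ergodic flow and $f$ is real. Taking $f$ proportional to $\1_A$ shows that $\lambda(A)\leq h(A)$. If $H$ is a subgroup then $\lambda(H)=h(H)=\mu\{t:\varphi(t)\notin H\}$. The {\em density} of $A$ in a coset $x+H$ is $|A\cap(x+H)|/|H|$.

The following two-point inequality is taken from the Appendix of \cite{Mon}.

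\begin{lemma} \label{lem:twopoint}
For $X,Y\in[0,1]$ we have $\sqrt{XY}+\sqrt{(1-X)(1-Y)}\leq\sqrt{1-(X-Y)^2}\leq 1-\frac12(X-Y)^2$.
\end{lemma}

To see it, put $X=\sin^2 a$ and $Y=\sin^2 b$ with $a,b$ between zero and a right angle. The left side is then $\cos(a-b)$, while $X-Y=\sin(a-b)\sin(a+b)$.

Fix $d\geq 1$ and let $D=2^{d+1}$. A {\em $k$-cube} is a tuple $(t,a_1,\ldots,a_k)\in U^{k+1}$. Its vertices are the points $t+a_I$, where $I\subset\{1,\ldots,k\}$ and $a_I=\sum_{i\in I}a_i$. By $k$ applications of the Cauchy--Schwarz inequality, a random $k$-cube has all its vertices in $T\subset U$ with probability at least $\mu(T)^{2^k}$. On every $(d+1)$-cube a polynomial of degree at most $d$ satisfies
\begin{equation} \label{eqn:cube}
\varphi(t)=\sum_{I\neq\emptyset}(-1)^{|I|+1}\varphi(t+a_I)\,,
\end{equation}
and the signs on the right add up to $1$.

\begin{definition}
For $T\subset U$ and $t\in U$ let
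$$
c_T(t)=\Prob_{a_1,\ldots,a_{d+1}}\left(t+a_I\in T\textrm{ for all }I\neq\emptyset\right).
$$
A set $K\subset U$ is {\em $\beta$-rich} if $c_K(t)\geq\beta$ for every $t\in K$.
\end{definition}

For fixed $t$ and $I\neq\emptyset$ the point $t+a_I$ is uniform. Hence a nonempty $\beta$-rich set has measure at least $\beta$, and for any $K,T\subset U$,
\begin{equation} \label{eqn:perturb}
c_T(t)\geq c_K(t)-D\,\mu(K\setminus T)\,.
\end{equation}

\begin{lemma} \label{lem:core}
If $0<\gamma<1$ then every $T\subset U$ contains a $(\gamma^D/D)$-rich set $K$ with $\mu(T\setminus K)\leq\gamma$.
\end{lemma}

\begin{proof}
Let $\beta=\gamma^D/D$. As long as the current set $T'$ has a point with $c_{T'}(t)<\beta$, delete one such point. The final set $K$ is $\beta$-rich. The deleted point can occupy any of $D$ positions in a cube, so by symmetry a deletion destroys at most $D\beta|U|^{d+1}$ of the $(d+1)$-cubes inside the current set. Every cube inside $T\setminus K$ is destroyed at some step. Therefore $\mu(T\setminus K)^D\leq D\beta=\gamma^D$.
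\end{proof}

A polynomial which is often nearly constant can take only a few values. We prove this in the Appendix.

\begin{lemma} \label{lem:torsion}
There is a constant $b_d\geq 1$ with the following property. Let $0<\beta\leq 1/2$, and let $q:U\to\R/\ZZ$ be a polynomial of degree at most $d$ which maps a set of measure at least $\beta$ into an arc of length $\beta^{b_d}$. Then $m\,(q-q(0))\equiv 0$ for some integer $1\leq m\leq\beta^{-b_d}$.
\end{lemma}

It follows that the steps indexed by a rich set satisfy a Poincar\'e inequality.

\begin{lemma} \label{lem:poincare}
Let $\varphi:U\to V$ have degree at most $d$, let $K$ be nonempty and $\beta$-rich, and let $H_0$ be the subgroup generated by $\{\varphi(t)-\varphi(t'):t,t'\in K\}$. Let $\Pi$ denote averaging over the cosets of $H_0$. Then every $f:V\to\R$ satisfies
$$
\E_t\,\1_K(t)\,\|f(\cdot+\varphi(t))-f\|^2\geq\sigma\,\|f-\Pi f\|^2
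\qquad\textrm{where}\quad
\sigma=\left(\frac{\beta}{2D}\right)^{2b_d+1}.
$$
\end{lemma}

\begin{proof}
Write $\e(y)$ for the standard character of $\R/\ZZ$ and $|y|$ for the distance from $y$ to $0$, so that $|1-\e(y)|\geq 4|y|$. By Parseval's identity it is enough to show that $\E_t\1_K(t)|1-\e(q(t))|^2\geq\sigma$ whenever $q=\xi\circ\varphi$ and $\xi:V\to\R/\ZZ$ is a homomorphism which does not vanish on $H_0$.

Let $\beta'=\beta/(2D)$, $\delta=(\beta')^{b_d}/3$ and $K'=\{t\in K:|q(t)|\leq\delta\}$. If $\mu(K\setminus K')\geq\beta'$ then the average is at least $16\beta'\delta^2\geq\sigma$, as required. Suppose instead that $\mu(K\setminus K')<\beta'$. Then $\mu(K')\geq\beta'$, so by Lemma \ref{lem:torsion} distinct values of $q$ are at distance at least $(\beta')^{b_d}>2\delta$. Thus $q$ is constant on $K'$. By \eqref{eqn:perturb} every $t\in K$ has $c_{K'}(t)\geq\beta/2>0$, and so \eqref{eqn:cube} shows that $q$ is constant on all of $K$. This means that $\xi$ vanishes on $H_0$, a contradiction.
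\end{proof}

%********************** Main theorem *********************

\section{A Cheeger Inequality with Subgroups} \label{sec:main}

The usual Cheeger inequality rounds an eigenfunction to one of its level sets, at the cost of a square root. Our main result rounds it to a coset, at an arbitrarily small additive cost.

\begin{theorem} \label{thm:main}
For each $d\geq 1$ there is a constant $C_d$ such that the following holds. Let $\varphi:U\to V$ be a polynomial of degree at most $d$ with $\varphi(0)=0$, and consider the walk it generates. Given $0<\epsilon\leq 1/2$ let $\rho=\exp(-\epsilon^{-C_d})$. Then for every nonempty $A\subset V$ there is a subgroup $H$ such that
$$
\lambda(A)\geq h(H)-\epsilon
$$
and $A$ has density at least $\rho$ in some coset of $H$.
\end{theorem}

We first replace $A$ by a probability density $F$ for which, given any fixed shift $z$, the ratio $F(x+z)/F(x)$ is nearly unchanged by a step of the walk. Next we show that $z$ may even be chosen after seeing the step. This lets us pass to a level set of $F$ in which the steps that stay inside look the same from neighboring points, and are closed under completing cubes. Such a set is then shown to be dense in a coset.

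It is necessary to follow the derivatives of the walk along with the walk itself. For $0\leq j\leq d+1$ let
$$
\varphi_j(t;a_1,\ldots,a_j)=\partial_{a_1}\cdots\partial_{a_j}\varphi(t)\,,
$$
and let $\nu_j$ be the distribution of $\varphi_j$ at uniform arguments. Thus $\nu_0$ is the step distribution and $\varphi_{d+1}\equiv 0$.

\begin{definition}
Let $F:V\to\R_+$ be a density, that is, $\E_xF(x)=1$. A function $\psi:V\to[0,1]$ is {\em $\kappa$-stable} for $F$ if for every $0\leq j\leq d$,
$$
\E_x\E_{s\sim\nu_j}\,\big(F(x)\wedge F(x+s)\big)\,\big(\psi(x)-\psi(x+s)\big)^2\leq\kappa\,,
$$
where $\wedge$ denotes the minimum. For $z\in V$ the {\em ratio} $\theta_z$ of $F$ is
$$
\theta_z(x)=\frac{F(x+z)}{F(x)+F(x+z)}\,,
$$
with $\theta_z(x)=0$ when the denominator vanishes.
\end{definition}

\subsection{Comparing with translates}

\begin{lemma} \label{lem:flat}
Let $A\subset V$ be nonempty, $0<\gamma\leq 1/d$, and $J$ a positive integer. There is a density $F$, supported on a union of at most $2^J$ translates of $A$, such that
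$$
\E_{x,t}\sqrt{F(x)F(x+\varphi(t))}\geq 1-\lambda(A)-d\gamma
$$
and every ratio $\theta_z$ of $F$ is $\frac{8}{\gamma J}$-stable.
\end{lemma}

\begin{proof}
Let $\bar\nu=\nu_0+\gamma(\nu_1+\cdots+\nu_d)$, and for $g:V\to\R_+$ put
$$
\B(g)=\sum_s\bar\nu(s)\,\E_x\,g(x)g(x+s)\,.
$$
Let $M_k$ be the maximum of $\B(g)$ over all $g\geq 0$ with $\|g\|=1$ whose support can be covered by $2^k$ translates of $A$. Then
$$
1-\lambda(A)\leq M_0\leq M_1\leq\cdots\leq 1+d\gamma\leq 2\,,
$$
and $M_0\geq 0$, so $M_{k+1}-M_k\leq 2/J$ for some $k<J$. Let $g$ attain $M_k$ and set $F=g^2$. The terms with $j\geq 1$ contribute at most $d\gamma$ to $\B(g)$, which gives the first claim.

Now fix $z$. Let $g_z(x)=g(x+z)$ and $w=\sqrt{g^2+g_z^2}$. The group is abelian, so $\B(g_z)=\B(g)=M_k$. The support of $w$ is covered by $2^{k+1}$ translates of $A$ and $\|w\|^2=2$, so $\B(w)\leq 2M_{k+1}$. Since $g=w\sqrt{1-\theta_z}$ and $g_z=w\sqrt{\theta_z}$, Lemma \ref{lem:twopoint} shows that for all $x,y\in V$,
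$$
w(x)w(y)-g(x)g(y)-g_z(x)g_z(y)\geq\frac12\,w(x)w(y)\,\big(\theta_z(x)-\theta_z(y)\big)^2\,.
$$
Set $y=x+s$, average over $x$ and sum against $\bar\nu$. The left side becomes $\B(w)-2M_k\leq 4/J$. To finish, note that $w(x)w(y)\geq F(x)\wedge F(y)$ and that $\bar\nu\geq\gamma\nu_j$ for each $j$.
\end{proof}

\subsection{Canonical paths}

Stability of $\psi$ is an average over steps, so it appears to say nothing about the steps $\varphi(t)$ for one value of $t$ which is known when $\psi$ is chosen. However, such a step can be replaced by a short path of steps, each of which is independent of $t$. The point is to keep the path inside the region where $F$ is large.

It is convenient to work with all level sets at once. Give $V\times(0,\infty)$ the product of $\pi$ and Lebesgue measure, let $V$ act on it by translating the first coordinate, and regard functions on $V$ as functions of that coordinate. The set
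$$
\Omega=\{(x,u):0<u<F(x)\}
$$
has measure $1$. The set of $u$ for which both $(x,u)$ and $(x+s,u)$ lie in $\Omega$ has length $F(x)\wedge F(x+s)$.

\begin{lemma} \label{lem:paths}
Let $F$ be a density, let $\kappa>0$, and for each $t\in U$ let $\psi_t$ be $\kappa$-stable. Then
$$
\E_{x,t}\,\big(F(x)\wedge F(x+\varphi(t))\big)\,\big|\psi_t(x)-\psi_t(x+\varphi(t))\big|\leq 3\,\kappa^{1/(D+2)}\,.
$$
\end{lemma}

\begin{proof}
Let $\delta=\kappa^{1/(D+2)}$. Let $B_0$ be the set of $(\omega,t)\in\Omega\times U$ for which $\omega+\varphi(t)\in\Omega$ and $|\psi_t(\omega)-\psi_t(\omega+\varphi(t))|>\delta$, and let $b$ be its measure. The quantity to be bounded is at most $\delta+b$, so it suffices to show that $b\leq 2\delta$.

We construct sets $B_j\subset\Omega\times U\times U^j$ for $j\leq d+1$. Think of $(\omega,t,\mathbf a)\in B_j$ as an edge from $\omega$ to $\omega+\varphi_j(t;\mathbf a)$. For every ordered pair of elements $(\omega,t,\mathbf a)$ and $(\omega,t',\mathbf a)$ of $B_j$, put the element
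\begin{equation} \label{eqn:newedge}
\big(\omega+\varphi_j(t';\mathbf a),\ t',\ (\mathbf a,t-t')\big)
\end{equation}
into $B_{j+1}$. Because $\varphi_{j+1}(t';\mathbf a,t-t')=\varphi_j(t;\mathbf a)-\varphi_j(t';\mathbf a)$, the new edge runs from the end of the second edge to the end of the first. By induction both ends of every edge of $B_j$ lie in $\Omega$. The map from $(\omega,t,t',\mathbf a)$ to \eqref{eqn:newedge} is a measure preserving bijection of $V\times(0,\infty)\times U^{j+2}$. As $\Omega\times U^j$ has measure $1$, the Cauchy--Schwarz inequality shows that the measure of $B_{j+1}$ is at least the square of that of $B_j$. Hence $B_{d+1}$ has measure at least $b^D$.

Now undo these bijections. Given $(\omega_0,t_0,t_1,\ldots,t_{d+1})$ define
$$
a_j=t_{j-1}-t_j
\qquad\textrm{and}\qquad
\omega_{j+1}=\omega_j+\varphi_j(t_{j+1};a_1,\ldots,a_j)\,.
$$
We have shown that, for a set of such tuples of measure at least $b^D$, the edge $(\omega_j,t_j,(a_1,\ldots,a_j))$ belongs to $B_j$ for every $0\leq j\leq d+1$. All these edges end at $\omega_0+\varphi(t_0)$, and since $\varphi_{d+1}\equiv 0$ this point is $\omega_{d+1}$. So $\omega_0,\ldots,\omega_{d+1}$ is a path in $\Omega$ joining the two ends of an edge of $B_0$. For some $j\leq d$ it follows that
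\begin{equation} \label{eqn:badstep}
\omega_j,\,\omega_{j+1}\in\Omega
\qquad\textrm{and}\qquad
|\psi_{t_0}(\omega_j)-\psi_{t_0}(\omega_{j+1})|>\frac{\delta}{d+1}\,.
\end{equation}

On the other hand, fix $t_0$ and $j$. Then $(t_{j+1},a_1,\ldots,a_j)$ is uniform on $U^{j+1}$, so the step from $\omega_j$ to $\omega_{j+1}$ has distribution $\nu_j$. For fixed $t_0,\ldots,t_{d+1}$ the map $\omega_0\mapsto\omega_j$ is a translation, and preserves measure. Stability of $\psi_{t_0}$ and Chebyshev's inequality therefore bound the measure of the tuples satisfying \eqref{eqn:badstep} by $(d+1)^2\kappa/\delta^2$. Summing over $j$ gives
$$
b^D\leq(d+1)^3\kappa/\delta^2=(d+1)^3\delta^D\leq(2\delta)^D\,. \qedhere
$$
\end{proof}

\subsection{Passing to a level set}

\begin{definition}
Given $S\subset V$ and $x\in S$, let $T(x)=\{t\in U:x+\varphi(t)\in S\}$ and
$$
\Delta_1(x)=\E_t\,\1_{T(x)}(t)\;\mu\big(T(x)\,\triangle\,T(x+\varphi(t))\big)\,,
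\qquad
\Delta_2(x)=\E_t\,\1_{U\setminus T(x)}(t)\;c_{T(x)}(t)\,.
$$
The {\em defect} $\dft(S)$ of a nonempty set $S$ is the average of $\Delta_1+\Delta_2$ over $S$.
\end{definition}

The average of $\mu(T(x))$ over $S$ is $1-h(S)$. A coset of a subgroup has defect zero, by \eqref{eqn:cube}.

\begin{lemma} \label{lem:level}
Let $0<\tau\leq 1/2$ and $\kappa=\big(\frac13(\tau^2/24D)^5\big)^{D+2}$. Let $F$ be a density whose ratios are all $\kappa$-stable, and suppose that $\alpha=\E_{x,t}\sqrt{F(x)F(x+\varphi(t))}$ is at least $2\tau$. Then some nonempty level set $S=\{F>u\}$, with $u>0$, satisfies
$$
1-h(S)\geq\alpha-2\tau
\qquad\textrm{and}\qquad
\dft(S)\leq\tau\,.
$$
\end{lemma}

\begin{proof}
Let $\kappa_1=(\tau^2/24D)^5$ and $\kappa_2=8\kappa_1^{1/5}=\tau^2/3D$. Abbreviate $s=\varphi(t)$, $a=F(x)$ and $b=F(x+s)$. By Lemma \ref{lem:paths}, for every way of choosing $z=z(t)$,
\begin{equation} \label{eqn:anyshift}
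\E_{x,t}\,(a\wedge b)\,\big|\theta_z(x)-\theta_z(x+s)\big|\leq\kappa_1\,.
\end{equation}

First we show that a typical step either leaves $F$ nearly unchanged or changes it by a large factor, in the sense that
\begin{equation} \label{eqn:cliff}
\E_{x,t}\big(\sqrt{ab}-a\wedge b\big)\leq\kappa_2\,.
\end{equation}
Let $R=\kappa_1^{-2/5}\geq 6$. Choose an $R$-Lipschitz function $\Psi:[0,1]\to[0,1]$ which equals $1$ on $[\frac12+\frac1R,1-\frac2R]$ and vanishes outside $(\frac12,1-\frac1R)$. Since $\theta_s(x)=b/(a+b)$, we have $a<b\leq Ra$ wherever $\Psi(\theta_s(x))>0$. Translation invariance gives $\E_x\,a\,\Psi(\theta_s(x))=\E_x\,b\,\Psi(\theta_s(x+s))$. So by \eqref{eqn:anyshift} with $z=s$,
$$
\E_{x,t}\,(b-a)\,\Psi(\theta_s(x))
=\E_{x,t}\,b\,\big(\Psi(\theta_s(x))-\Psi(\theta_s(x+s))\big)\leq R^2\kappa_1\,.
$$
If $\frac12\leq\theta_s(x)\leq\frac12+\frac1R$ then $b-a\leq 2(a+b)/R$, and if $\theta_s(x)\geq 1-\frac2R$ then $\sqrt{ab}\leq(a+b)\sqrt{2/R}$. Thus in all cases
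$$
(\sqrt{ab}-a)\,\1_{b\geq a}\leq(b-a)\,\Psi(\theta_s(x))+(a+b)\sqrt{2/R}\,,
$$
and the average of the right side is at most $R^2\kappa_1+2\sqrt{2/R}\leq\kappa_2/2$. The terms with $a>b$ are handled by exchanging $x$ with $x+s$ and using \eqref{eqn:anyshift} with $z=-s$. This proves \eqref{eqn:cliff}.

Next, let $N(s,z)$ be the measure of the set of $\omega$ such that $\omega$ and $\omega+s$ both lie in $\Omega$, while exactly one of $\omega+z$ and $\omega+s+z$ does. We claim that
\begin{equation} \label{eqn:square}
\E_t\,\max_{z\in V}\,N(\varphi(t),z)\leq 3\kappa_2\,.
\end{equation}
Fix $x,s,z$ with $m=a\wedge b>0$, and write $F(x+z)=ra$ and $F(x+s+z)=r'b$. The levels $u$ which are counted at $x$ have total length
$$
\big|m\wedge ra-m\wedge r'b\big|=m\,\big|1\wedge(ra/m)-1\wedge(r'b/m)\big|\,.
$$
For $\ell\geq 1$ we have $0\leq 1\wedge\ell r-1\wedge r\leq 1-1/\ell\leq 2(\sqrt\ell-1)$. Also $|1\wedge r-1\wedge r'|\leq 4|\theta_z(x)-\theta_z(x+s)|$, because $r=\theta_z(x)/(1-\theta_z(x))$ and similarly for $r'$. One of $a/m$ and $b/m$ equals $1$, so the length is at most
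$$
4m\,|\theta_z(x)-\theta_z(x+s)|+2\big(\sqrt{ab}-m\big)\,.
$$
Averaging and using \eqref{eqn:anyshift} and \eqref{eqn:cliff} gives the bound $4\kappa_1+2\kappa_2\leq 3\kappa_2$, as claimed.

Let $S_u=\{F>u\}$, and for $\omega=(x,u)\in\Omega$ define $\Delta_1(\omega)$ and $\Delta_2(\omega)$ with respect to $S_u$. Then
$$
\int_\Omega\Delta_1=\E_{t,t'}\,N(\varphi(t),\varphi(t'))\leq 3\kappa_2\,.
$$
For $\Delta_2$, consider a random $(d+1)$-cube with base point $t$. List its other vertices, in a fixed order, as $t_1,\ldots,t_{D-1}$. Let $0=z_0,z_1,\ldots,z_{D-1}=\varphi(t)$ be the partial sums of \eqref{eqn:cube}, so that $z_k-z_{k-1}=\pm\varphi(t_k)$. Suppose that $\omega$ and all the points $\omega+\varphi(t_k)$ lie in $\Omega$, but that $\omega+\varphi(t)$ does not. Then for some $k$ exactly one of $\omega+z_{k-1}$ and $\omega+z_k$ lies in $\Omega$. So $\omega$ is counted by $N(\varphi(t_k),z)$, where $z$ is $z_{k-1}$ or $z_k$ according to the sign. Each $t_k$ is uniform and $z$ does not depend on $\omega$, so \eqref{eqn:square} gives $\int_\Omega\Delta_2\leq 3(D-1)\kappa_2$.

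Altogether $\int_\Omega(\Delta_1+\Delta_2)\leq\tau^2$. By \eqref{eqn:cliff},
$$
\int_0^{\max F}\pi(S_u)\left(1-h(S_u)-\frac{\dft(S_u)}{\tau}\right)du
\geq\E_{x,t}(a\wedge b)-\tau\geq\alpha-2\tau\,.
$$
Since $\int\pi(S_u)\,du=1$, there is a level at which the bracket is at least $\alpha-2\tau\geq 0$. Both conclusions hold at this level.
\end{proof}

\subsection{Finding the subgroup}

In a set of small defect $T(x)$ changes little in one step, but it might still drift far in many steps. Closure under cubes prevents this.

\begin{lemma} \label{lem:subgroup}
Let $0<\epsilon\leq 1/2$, and put
$$
\beta=\frac{(\epsilon/4)^D}{D}\,,\qquad
\sigma=\left(\frac{\beta}{2D}\right)^{2b_d+1},\qquad
\tau=\left(\frac{\sigma}{8}\right)^4.
$$
Suppose that $S\subset V$ is nonempty, $1-h(S)>\epsilon/2$ and $\dft(S)\leq\tau$. Then there is a subgroup $H$ with $h(H)\leq h(S)+\epsilon/2$ such that $S$ has density at least $\beta^{b_d}/2$ in some coset of $H$.
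\end{lemma}

\begin{proof}
Call $x\in S$ {\em good} if $\Delta_2(x)\leq\sqrt\tau$. For $x\in S$ and $t\in T(x)$, call the step $(x,t)$ {\em good} if $x$ and $x+\varphi(t)$ are good and $\mu(T(x)\triangle T(x+\varphi(t)))\leq\sqrt\tau$. Let $\ell(x)$ be the measure of the set of $t\in T(x)$ for which $(x,t)$ is not good. By Markov's inequality, each of the three conditions fails for a set of pairs $(x,t)$ of measure at most $\sqrt\tau$ in $S\times U$. (For the second, use that $x\mapsto x+\varphi(t)$ is injective.) Thus $\ell$ has average at most $3\sqrt\tau$ over $S$.

Split $S$ into the connected components of the undirected graph formed by the good steps. Some component $C$ satisfies
\begin{equation} \label{eqn:component}
\E_{x\in C}\big(\mu(T(x))-\tau^{-1/4}\ell(x)\big)\geq 1-h(S)-3\tau^{1/4}\geq 1-h(S)-\epsilon/4>0\,.
\end{equation}
A point which is not good is a component by itself and has $\ell(x)=\mu(T(x))$, so all points of $C$ are good. By \eqref{eqn:component} we have $\E_{x\in C}\,\ell(x)\leq\tau^{1/4}$, and some $x_0\in C$ has $\mu(T(x_0))\geq 1-h(S)-\epsilon/4$. Lemma \ref{lem:core} gives a $\beta$-rich set $K\subset T(x_0)$ with
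$$
\mu(K)\geq 1-h(S)-\epsilon/2>0\,.
$$

We claim that
\begin{equation} \label{eqn:nodrift}
\mu(K\setminus T(x))\leq 2\sqrt\tau/\beta\qquad\textrm{for every }x\in C\,.
\end{equation}
This is true at $x_0$. Suppose it is true at $x$, and that $x'$ is joined to $x$ by a good step. Then $\mu(K\setminus T(x'))\leq 3\sqrt\tau/\beta\leq\beta/(2D)$. By \eqref{eqn:perturb} every $t\in K$ has $c_{T(x')}(t)\geq\beta/2$, and so
$$
\sqrt\tau\geq\Delta_2(x')\geq\frac{\beta}{2}\,\mu(K\setminus T(x'))\,.
$$
This is \eqref{eqn:nodrift} at $x'$, with no loss in the constant. The claim follows because $C$ is connected.

If $x\in C$ and $x+\varphi(t)\notin C$, then either $t\notin T(x)$ or the step $(x,t)$ is not good. Therefore
$$
\E_t\,\1_K(t)\,\|\1_C(\cdot+\varphi(t))-\1_C\|^2\leq 2\pi(C)\left(\frac{2\sqrt\tau}{\beta}+\tau^{1/4}\right)\leq\frac{\sigma}{2}\,\pi(C)\,.
$$
Let $H_0$ and $\Pi$ be as in Lemma \ref{lem:poincare}. That lemma gives $\|\1_C-\Pi\1_C\|^2\leq\pi(C)/2$, or equivalently $\langle\1_C,\Pi\1_C\rangle\geq\pi(C)/2$. So $C$ has density at least $1/2$ in some coset of $H_0$.

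Finally, all the steps $\varphi(t)$ with $t\in K$ lie in one coset $y+H_0$. Let $n$ be the order of $y$ in $V/H_0$, and choose a homomorphism $\xi:V\to\R/\ZZ$ which vanishes on $H_0$ and for which $\xi(y)$ has order $n$. The polynomial $\xi\circ\varphi$ vanishes at $0$ and equals $\xi(y)$ on $K$, and $\mu(K)\geq\beta$. Lemma \ref{lem:torsion} gives $n\leq\beta^{-b_d}$. Let $H$ be the subgroup generated by $H_0$ and $y$. Then $1-h(H)\geq\mu(K)$, and $S$ has density at least $1/(2n)$ in a coset of $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\lambda(A)\geq 1-\epsilon$ then $H=\{0\}$ will do, so assume that $1-\lambda(A)>\epsilon$. Define $\beta$ and $\tau$ as in Lemma \ref{lem:subgroup}, and then $\kappa$ as in Lemma \ref{lem:level}. Note that $2\tau\leq\epsilon/4$. Apply Lemma \ref{lem:flat} with $\gamma=\epsilon/(4d)$ and $J=\lceil 8/(\gamma\kappa)\rceil$. It gives a density $F$ with $\kappa$-stable ratios and with $\alpha\geq 1-\lambda(A)-\epsilon/4\geq 2\tau$.

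By Lemma \ref{lem:level} there is a set $S$, covered by $2^J$ translates of $A$, with $\dft(S)\leq\tau$ and $h(S)\leq\lambda(A)+\epsilon/2<1-\epsilon/2$. Lemma \ref{lem:subgroup} then gives a subgroup $H$ with $h(H)\leq\lambda(A)+\epsilon$, and a coset of $H$ in which $S$ has density at least $\beta^{b_d}/2$. One of the translates of $A$ has density at least $2^{-J-1}\beta^{b_d}$ in this coset, so $A$ has that density in another coset of $H$. Both $J$ and $1/\beta$ are bounded by powers of $1/\epsilon$ which depend only on $d$. The density is therefore at least $\exp(-\epsilon^{-C_d})$ for a suitable $C_d$.
\end{proof}

\begin{remark}
Some hypothesis on the step distribution is needed. For simple random walk on a cycle of large prime length, an arc of $k$ points has conductance $1/k$, yet it is dense only in cosets of the trivial subgroup, whose conductance is $1$. The constant map $\varphi\equiv 1$ on the same cycle shows that the condition $\varphi(0)=0$ cannot be dropped.
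\end{remark}

%**************** Cheeger Inequalities ***************

\section{Cheeger Inequalities} \label{sec:cheeger}

We now apply Theorem \ref{thm:main}, first to sets of a given size and then to walks whose poorly expanding subgroups can be listed. In this section and the next, $\rho=\exp(-\epsilon^{-C_d})$ with $0<\epsilon\leq 1/2$.

\subsection{Edge expansion}

For $r\geq 1/|V|$ define the spectral, conductance and subgroup profiles by
$$
\lambda(r)=\min_{0<\pi(A)\leq r}\lambda(A)\,,\qquad
h(r)=\min_{0<\pi(A)\leq r}h(A)\,,\qquad
h_{sub}(r)=\min_{\substack{H\textrm{ subgroup}\\ \pi(H)\leq r}}h(H)\,.
$$
For a general kernel the Cheeger argument gives $\lambda(r)\geq h(r)^2/2$, see \cite{GMT}. For a polynomial walk the three profiles agree, up to a small additive error and a bounded change of scale.

\begin{corollary} \label{cor:profile}
The walk generated by a polynomial $\varphi$ of degree at most $d$ with $\varphi(0)=0$ satisfies
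$$
h_{sub}(r)\geq h(r)\geq\lambda(r)\geq h_{sub}(r/\rho)-\epsilon\geq h(r/\rho)-\epsilon\,.
$$
In particular $\lambda(r)\geq h_{sub}(\sqrt r)-\left(\frac12\log\frac1r\right)^{-1/C_d}$ once $r$ is small enough in terms of $d$.
\end{corollary}

\begin{proof}
If $\pi(A)\leq r$ and $A$ has density at least $\rho$ in a coset of $H$, then $\pi(H)\leq r/\rho$. So the third inequality is a consequence of Theorem \ref{thm:main}, and the others hold by definition. For the last statement choose $\epsilon$ so that $\rho=\sqrt r$.
\end{proof}

The two ends of the range are both of interest. A sequence of walks of bounded degree has sets of vanishing measure and vanishing conductance only if it has subgroups of this kind. At the other end, all sets of vanishing measure have conductance tending to $1$ as soon as all subgroups of vanishing measure do.

\subsection{Tensors and multilinear steps}

Let $p$ be prime. For $I\subset[d]=\{1,\ldots,d\}$ write $\F^I=\bigotimes_{i\in I}\F_p^{n_i}$, so that $\F^{[d]}$ is the space of tensors of order $d$. The following notion is due to Gowers and Janzer \cite{GJ}.

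\begin{definition}
A subspace $W\subset\F^{[d]}$ is {\em $k$-simple} if
$$
W=\bigcap_{\emptyset\neq I\subset[d]}H_I\otimes\F^{[d]\setminus I}\,,
$$
where each $H_I$ is a subspace of $\F^I$ of codimension at most $k$.
\end{definition}

A set $A$ of tensors is called {\em $\eta$-closed} if a random element of $A$ plus a random rank one tensor lies in $A$ with probability at least $\eta$. Gowers and Janzer conjectured, for $p=2$, that every $\eta$-closed set has density at least $\rho(d,\eta)>0$ in a translate of a $k(d,\eta)$-simple subspace. To describe the subgroups supplied by Theorem \ref{thm:main} we use a result of Janzer \cite{Jan} and Mili\'cevi\'c \cite{Mil}.

\begin{theorem}[\cite{Jan,Mil}] \label{thm:rank}
For every prime $p$ and $n\geq 2$ there is a constant $c$ with the following property. Let $\Phi$ be an $n$-linear form on a product of finite dimensional $\F_p$-spaces, and suppose that the average of $\e(\Phi/p)$ is at least $\delta$, where $0<\delta\leq 1/2$. Then $\Phi$ is a sum of at most $c\,(\log_2(1/\delta))^c$ products of two multilinear forms, the two factors in each product depending on complementary nonempty sets of the variables.
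\end{theorem}

\begin{theorem} \label{thm:tensor}
Let $L:\F^{[d]}\to V$ be a linear map to a finite $\F_p$-space, and consider the walk on $V$ with step $L(u_1\otimes\cdots\otimes u_d)$, where the $u_i\in\F_p^{n_i}$ are independent and uniform. Suppose that $\lambda(A)\leq 1-\eta$, where $0<\eta\leq 1$. Then there is a $k$-simple subspace $W$, with
$$
k\leq c\left(\log_2\frac2\eta\right)^c\qquad\textrm{and}\qquad c=c(d,p)\,,
$$
such that $A$ has density at least $\exp(-(2/\eta)^{C_d})$ in some coset of $L(W)$. In particular the conjecture of Gowers and Janzer is true.
\end{theorem}

\begin{proof}
The step is a polynomial of degree at most $d$ which vanishes at $0$. Theorem \ref{thm:main} with $\epsilon=\eta/2$ gives a subgroup $H$ with $1-h(H)\geq\eta/2$, in a coset of which $A$ has the stated density. Let $Z$ be the space of linear functionals on $\F^{[d]}$ which vanish on $L^{-1}(H)$, and consider the $(d+1)$-linear form
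$$
\Phi(\zeta,u_1,\ldots,u_d)=\zeta(u_1\otimes\cdots\otimes u_d)\,,\qquad\zeta\in Z\,.
$$
Averaging first over $\zeta$ shows that the average of $\e(\Phi/p)$ is $1-h(H)$. By Theorem \ref{thm:rank},
$$
\Phi(\zeta,u_1,\ldots,u_d)=\sum_{j=1}^k\Phi_j\big((u_i)_{i\in I_j}\big)\;\Phi_j'\big(\zeta,(u_i)_{i\notin I_j}\big)\,,
$$
where $k$ obeys the stated bound and the sets $I_j\subset[d]$ are nonempty. Regard $\Phi_j$ as a linear functional on $\F^{I_j}$. Let $H_I$ be the common kernel of those $\Phi_j$ with $I_j=I$, and let $W$ be the corresponding $k$-simple subspace. Every $\zeta\in Z$ vanishes on $W$, so $L(W)\subset H$. A coset of $H$ is a disjoint union of cosets of $L(W)$, and in one of these $A$ is at least as dense as in the whole.

For the last statement take $L$ to be the identity. An $\eta$-closed set has $\lambda(A)\leq h(A)\leq 1-\eta$. It does not matter whether the zero tensor is counted as having rank one, since including it can only lower $h(A)$.
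\end{proof}

\begin{example}
Let $d=2$ and let $L$ be the identity. A $k$-simple subspace has index at most $p^k$ in $H_{\{1\}}\otimes H_{\{2\}}$, so $A$ is dense in a coset of the latter space. Such a coset is defined by prescribing at most $k$ combinations of the rows and $k$ combinations of the columns. For $p=2$ this is the theorem of Khot, Minzer and Safra, in the form given in \cite{BKS}.
\end{example}

\begin{example}
Let $V$ be the space of polynomial functions of degree at most $d$ on $\F_2^n$, and let the step be a product of $d$ random affine functions. Apart from degenerate products this is the short code graph of Barak, Gopalan, H{\aa}stad, Meka, Raghavendra and Steurer \cite{BGHMRS}. The step is multilinear in its $d$ factors. So Theorem \ref{thm:tensor} applies to every set, however small, whose conductance is bounded away from $1$.
\end{example}

\begin{remark}
We have not tried to optimize $\rho$. For matrices the method of \cite{EKL} gives a density which is quasi-polynomial in $\eta$, and this is better than ours. The identity map on $\ZZ/p\ZZ$, with $p$ large, shows that $\rho$ cannot exceed $\epsilon$ in Theorem \ref{thm:main}. We do not know the correct order.
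\end{remark}

%******************************* Smallest eigenvalue ********************

\section{Vertex expansion and the smallest eigenvalue} \label{sec:smallest}

In \cite{Mon} the smallest eigenvalue is controlled by the flow from a set into other sets of prescribed size. For polynomial walks all such flows can again be bounded in terms of subgroups. The relevant quantity is the collision probability
$$
\chi(H)=\frac{\|\P\1_H\|^2}{\|\1_H\|^2}=\Prob_{t,t'}\big(\varphi(t)-\varphi(t')\in H\big)\,.
$$

\begin{corollary} \label{cor:singular}
Let $\varphi$ be a polynomial of degree at most $d$, not necessarily vanishing at $0$. Given nonempty $A\subset V$, let $\eta$ be the largest value of $\chi(H)$ over the subgroups $H$ such that $A$ has density at least $\rho$ in a coset of $H$. Then every $f$ supported on $A$ satisfies
$$
\|\P f\|^2\leq(\eta+\epsilon)\,\|f\|^2\,.
$$
Consequently every eigenvalue of the matrix $(\P(x,y))_{x,y\in A}$ has modulus at most $\sqrt{\eta+\epsilon}$, and for all $B\subset V$,
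$$
\Q(A,B)\leq\sqrt{(\eta+\epsilon)\,\pi(A)\pi(B)}
\qquad\textrm{and}\qquad
\pi\big(A+\varphi(U)\big)\geq\frac{\pi(A)}{\eta+\epsilon}\,.
$$
\end{corollary}

\begin{proof}
The kernel $\P^*\P=\P\P^*$ is generated by $(t,t')\mapsto\varphi(t)-\varphi(t')$. This is a polynomial on $U\times U$ of degree at most $d$ which vanishes at $0$, and the conductance of a subgroup for this walk is $1-\chi(H)$. Theorem \ref{thm:main} gives the first inequality for real $f$, and the complex case follows by taking real and imaginary parts. The bound on eigenvalues is immediate. Since $\Q(A,B)=\langle\P^*\1_A,\1_B\rangle$ and $\|\P^*\1_A\|=\|\P\1_A\|$, the bound on flow follows from the Cauchy--Schwarz inequality. For the last bound take $B=A+\varphi(U)$, for which $\Q(A,B)=\pi(A)$.
\end{proof}

By the definition of $\chi$, the first inequality of the corollary is sharp up to $\epsilon$.

%*********************** Bibliography ********************************

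%************************ Appendix *******************************

\section*{Appendix}

It remains to prove Lemma \ref{lem:torsion}. The argument is a form of Weyl differencing.

\begin{proof}[Proof of Lemma \ref{lem:torsion}]
We use induction on $d$, starting from the trivial case $d=0$ with $b_0=1$. Below, $O(1)$ stands for a constant which depends only on $d$ and not on the choice of $b_d$. Since $\beta\leq 1/2$, constant factors can be absorbed into powers of $\beta$. Suppose that $q$ maps a set $T$ with $\mu(T)\geq\beta$ into an arc of length $\delta=\beta^{b_d}$.

The function $\Lambda(a_1,\ldots,a_d)=\partial_{a_1}\cdots\partial_{a_d}q(t)$ does not depend on $t$ and is additive in each variable. If a $d$-cube with these directions has all its vertices in $T$ then $|\Lambda(a_1,\ldots,a_d)|\leq 2^d\delta$. So this inequality holds for a proportion at least $\beta_1=\beta^{2^d}$ of all $(a_1,\ldots,a_d)$. For a proportion at least $\beta_1/2$ of all $(a_2,\ldots,a_d)$, it then holds for a proportion at least $\beta_1/2$ of all $a_1$. For such $(a_2,\ldots,a_d)$ the homomorphism $\Lambda(\cdot,a_2,\ldots,a_d)$ is equidistributed on a cyclic subgroup of $\R/\ZZ$, of order $n$ say, and hence
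$$
\beta_1/2\leq 2^{d+1}\delta+1/n\,.
$$
If $b_d$ is large enough this gives $n\leq 4/\beta_1$. By the pigeonhole principle, the following statement is true for $i=1$.
\begin{quote}
There is a positive integer $m_i\leq\beta^{-O(1)}$ such that, for a proportion at least $\beta^{O(1)}$ of all $(a_{i+1},\ldots,a_d)$, the function $m_i\Lambda(\cdot,\ldots,\cdot,a_{i+1},\ldots,a_d)$ vanishes identically.
\end{quote}
Suppose it is true for some $i<d$. For fixed $(a_{i+2},\ldots,a_d)$, the elements $a_{i+1}$ for which the function vanishes form a subgroup of $U$. For a proportion at least $\beta^{O(1)}$ of all $(a_{i+2},\ldots,a_d)$ this subgroup has index at most $\beta^{-O(1)}$. Let $n$ be the most common such index. A subgroup of index $n$ contains $na$ for every $a\in U$, so the statement is true for $i+1$ with $m_{i+1}=nm_i$.

We conclude that $m_d\Lambda\equiv 0$ with $m_d\leq\beta^{-O(1)}$. Thus $m_dq$ has degree at most $d-1$. It maps $T$ into an arc of length $m_d\delta$, which is at most $\beta^{b_{d-1}}$ if $b_d$ is large enough. By induction $m'm_d(q-q(0))\equiv 0$ for some $1\leq m'\leq\beta^{-b_{d-1}}$. Finally $m'm_d\leq\beta^{-b_d}$, again for $b_d$ large enough.
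\end{proof}

\end{document}
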